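\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Sch}{\mathrm{Sch}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}

\title{A short proof of the Baum--Connes conjecture\\ with coefficients for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This article gives a short proof of Lafforgue's theorem~\cite{L12} that Gromov hyperbolic groups satisfy the Baum--Connes conjecture with coefficients.

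For a locally compact group $G$ and a $G$-$C^*$-algebra $A$, Baum, Connes and Higson~\cite{BCH} defined an assembly map
$$\mu_{\red}^{G,A}:K_*^{\mathrm{top}}(G,A)\to K_*(C^*_{\red}(G,A)).$$
The conjecture with coefficients for $G$ says that it is bijective for every $A$. When $G$ is hyperbolic, injectivity is due to Kasparov and Skandalis~\cite{KS94,KS03}. Surjectivity was obtained for $A=\C$ in~\cite{L02,MY}, for commutative $A$ in~\cite{L07}, and in general in~\cite{L12}, a paper of almost two hundred pages. The accounts~\cite{Pu,GJV} follow that proof, and we know of no other.

We prove the theorem in the generality of~\cite{L12}, which requires the following terms.

\begin{defi}
Let $(X,d)$ be a metric space. It is \emph{hyperbolic} if, for some $\delta\ge0$ and all $x,y,z,t\in X$,
\begin{equation}\label{four}
d(x,z)+d(y,t)\le\max\big(d(x,y)+d(z,t),\ d(x,t)+d(y,z)\big)+\delta .
\end{equation}
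It is \emph{weakly geodesic} if, for some $\delta\ge 0$, the closed balls $B(x,s)$ and $B(y,d(x,y)-s+\delta)$ meet whenever $0\le s\le d(x,y)+\delta$. It is \emph{uniformly locally finite} if $\sup_x\#B(x,r)<\infty$ for each $r$.
\end{defi}

\begin{thm}[Lafforgue]\label{main}
Suppose that a locally compact group $G$ has a continuous, proper, isometric action on a metric space which is hyperbolic, weakly geodesic and uniformly locally finite. Then $\mu_{\red}^{G,A}$ is bijective for every $G$-$C^*$-algebra $A$.
\end{thm}

Here is the idea. As in~\cite{L02,L12}, we conjugate the boundary operator of a Rips complex by $e^{\tau\rho}$, where $\rho$ is an averaged distance to a base point. For large $\tau$ the complex is contractible in $\ell^2$ and defines a Kasparov cycle. The problem is to let $\tau$ decrease almost to $0$, where $\ell^2$ is no longer suitable. Most of~\cite{L12} is spent on Hilbert norms for which the complex stays contractible while $G$ acts with small exponential growth.

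We construct no such representations. We tensor the complex with the regular representation of the crossed product first, and only then choose a norm. A vector is now a function of a base point $x$ and a simplex $\sigma$. The crossed product acts on $x$, and the contraction moves $\sigma$ towards $x$. Since triangles are thin, the point reached lies either near the geodesic from $x$ to a fixed origin or near the geodesic from $\sigma$ to that origin. So it essentially depends on only one of the two variables. The Banach norm~\eqref{star} is designed so that moves of this kind are contractive. A second saving is that we take indices of complexes. Only the boundary operator then has to be equivariant modulo compact operators, and the contraction can be the obvious one.

Several ingredients come from earlier work. The deformation goes back to Julg and Valette~\cite{JV} for trees, and its use with Banach norms to~\cite{L02}. The spectral radius argument in \S\ref{conclusion} is a form of an idea of Higson used in~\cite{L10,L12}. Averaged distances were introduced by Mineyev and Yu~\cite{MY}. Ours is a simplified version of the one in~\cite[\S3.5]{L12}, and uses the nested sets argument of~\cite{KS03}. The finiteness statements rest on Cannon's cone types~\cite{Ca}. Cutting spheres into sets of bounded Schur norm follows Ozawa's proof of weak amenability~\cite{Oz}, and~\eqref{star} is Pietsch's $2$-summing norm. Finally, we do not identify our cycle with the $\gamma$ element by explicit homotopies. We pass through an amenable compact space and apply Tu's theorem, as Higson did in~\cite{Hi}. No result of~\cite{L02,L10,L12} is used.

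\section{Structure of the proof}\label{structure}

We first replace the metric space by a graph. Join two points of $X$ when their distance is at most $\delta+1$, and let $d'$ be the graph distance. Then $d\le(\delta+1)d'$. Repeated use of weak geodesicity with $s=\delta+1$ gives $d'\le d+1$. Now $(X,d)$ embeds isometrically in a geodesic hyperbolic space~\cite[Theorem~4.1]{BS}. The graph embeds quasi-isometrically in that space, and is therefore hyperbolic~\cite[III.H.1.9]{BH}.

From now on, $X$ is thus the vertex set of a connected graph with degrees at most $K\ge2$, whose distance $d$ satisfies~\eqref{four} for an integer $\delta\ge1$. The group $\Gamma=\Aut(X)$ is locally compact and second countable, and $G\to\Gamma$ is continuous and proper. By restriction and descent, $KK_\Gamma(\C,\C)$ acts on $K_*(C^*_{\red}(G,A))$.

Injectivity in Theorem~\ref{main} is the theorem of Kasparov and Skandalis~\cite{KS94,KS03}. For surjectivity we may assume that $A$ is separable and $G$ is second countable. Indeed $G$ is $\sigma$-compact, so every $K$-theory class comes from a separable invariant subalgebra of $A$. For separable $A$, the Kakutani--Kodaira theorem gives arbitrarily small compact normal subgroups $G_0$, acting trivially on $X$ and $A$, with $G/G_0$ second countable. The algebra $C^*_{\red}(G,A)$ is the inductive limit of its direct summands $C^*_{\red}(G/G_0,A)$, compatibly with the assembly maps.

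We use three further published results.
\begin{itemize}
\item[(A)] The action of $\Gamma$ on the Gromov boundary $\partial X$ is topologically amenable~\cite{Ad,Kai}. For actions of second countable groups on compact metrizable spaces, topological amenability is equivalent to Borel amenability~\cite{Re}.
\item[(B)] If $\Gamma$ acts amenably on a compact metrizable space $Y$, then the identity of $C(Y)$ factors in $KK_\Gamma$ through a proper $\Gamma$-$C^*$-algebra. This is Tu's theorem~\cite[Lemme~3.5, Th\'eor\`eme~9.3]{Tu} for the groupoid $Y\rtimes\Gamma$.
\item[(C)] The assembly map is bijective when the coefficient algebra is proper~\cite{CEM}.
\end{itemize}
The rest of the article proves the following statement.

\begin{thm}\label{omega}
There is a class $\omega\in KK_\Gamma(\C,\C)$ such that

a) $\omega$ is in the image of $KK_\Gamma(C(Y),\C)\to KK_\Gamma(\C,\C)$ for a compact metrizable space $Y$ on which $\Gamma$ acts amenably;

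b) $\omega$ acts as the identity on $K_*(C^*_{\red}(G,A))$ for all $G$ and $A$ as above.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main} assuming Theorem~\ref{omega}]
By a) and (B), $\omega$ factors through a proper $\Gamma$-algebra $P$. By b), the resulting map
$$K_*(C^*_{\red}(G,P\otimes A))\to K_*(C^*_{\red}(G,A))$$
is onto. The $G$-algebra $P\otimes A$ is proper. By (C) and the naturality of assembly with respect to $KK_G$, the image of this map is contained in that of $\mu_{\red}^{G,A}$.
\end{proof}

We fix an origin $o\in X$ and write $|x|=d(o,x)$. The symbols $C$ and $O(1)$, and the phrase ``boundedly many'', refer to bounds depending only on $\delta$, $K$ and the parameters $\lambda$, $l$ of the statement at hand. Dependence on $l$ is written $C(l)$.

\section{The case of trees}

This section only motivates the norm, and nothing in it is used later. Let $X$ be a regular tree of degree $q+1$. The terms of the contraction are modelled on the operator which pushes a function $f(x,a)$ forward along $(x,a)\mapsto(x,b)$, where $b$ is the point of $[a,x]$ at distance $r$ from $a$. On $\ell^2(X\times X)$ its norm is of order $q^{r/2}$. The weight $e^{\tau d(x,a)}$ gains only a factor $e^{-\tau r}$, which is not enough for small $\tau$.

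Now fix $n=d(x,a)$ and $j=|a|-|x|$. The geodesic from $a$ to $x$ makes $k'=(n+j)/2$ steps towards $o$, then $k=(n-j)/2$ steps away from $o$. Write $y^{(i)}$ for the $i$-th ancestor of $y$. Then $b=a^{(r)}$ if $r\le k'$, and $b=x^{(n-r)}$ otherwise. In both cases the push-forward does not increase
$$\sup_w\Big(\sum_x\Big\|\sum_a f(x,a)\,w_a\Big\|^2\Big)^{1/2},$$
where the $w_a$ range over the unit ball of a Hilbert space. Operators on $\ell^2(X)$, acting on the variable $x$, are also bounded for this norm. The indicator function of the set of pairs with given $n$ and $j$ is
$$1_{x^{(k)}=a^{(k')}}-1_{x^{(k-1)}=a^{(k'-1)}},$$
the second term being absent if $kk'=0$. Each term is the scalar product of a vector depending on $x$ and a vector depending on $a$, both of norm at most $1$. Restricting to this set therefore costs a factor at most $2$.

Finally, $d(x,a)-d(x',a)$ does not change when $a$ moves slightly, far from $x$ and $x'$. This is what makes commutators compact. In a general hyperbolic graph it fails, and we shall have to average $d$.

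\section{Construction of the spaces and operators}

\subsection{Cone types}

For an integer $\lambda\ge0$, let $I_\lambda(x,a)=\{c:d(x,c)+d(c,a)\le d(x,a)+\lambda\}$. If $c\in I_\lambda(x,a)$ and $y\in X$, then~\eqref{four} gives
\begin{equation}\label{H}
d(y,c)\le\max\big(d(y,x)-d(x,c),\ d(y,a)-d(a,c)\big)+\lambda+\delta .
\end{equation}
Equivalently, $c\in I_{\lambda+\delta}(x,y)\cup I_{\lambda+\delta}(y,a)$.

\begin{lem}\label{geom}
Let $b,c\in I_\lambda(x,a)$.

a) We have $d(b,c)\le|d(x,b)-d(x,c)|+\lambda+\delta$. Every geodesic from $x$ to $a$ meets $B(c,2\lambda+\delta)$.

b) If $d(x,b)\le d(x,c)+\lambda$, then $b\in I_{4\lambda+\delta}(x,c)$ and $c\in I_{4\lambda+\delta}(b,a)$.

c) If $d(a,a')\le d(a,c)$, then $c\in I_{2\lambda+2\delta}(x,a')$.

d) If $d(x,\cdot)-d(x',\cdot)$ is constant on $B(c,2\lambda+3\delta)$, then it takes the same value at $a$.
\end{lem}

\begin{proof}
For a), bound $d(b,c)+d(x,a)$ by~\eqref{four}. Then take for $b$ the point of the geodesic at distance $\min(d(x,c),d(x,a))$ from $x$.

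In b), part a) gives $d(x,b)+d(b,c)\le d(x,c)+3\lambda+\delta$, which is the first assertion. Adding $d(c,a)$ to both sides gives the second.

In c), \eqref{H} with $y=a'$ shows that $c\in I_{\lambda+\delta}(x,a')$ or $d(a',c)\le\lambda+\delta$.

For d), put $R=2\lambda+3\delta$. If $d(x,c)<R$, then $x$ is a local minimum of $d(x',\cdot)$, so $x=x'$. Otherwise take $z\in I_0(x,c)$ at distance $R$ from $c$. Then $d(x',z)=d(x',c)-R$, so $d(x,x')\le d(x,c)+d(c,x')-2R$. Thus $c\notin I_{\lambda+\delta}(x,x')$, and $c\in I_{\lambda+\delta}(x',a)$ by~\eqref{H}. By a), for $y=x$ and for $y=x'$ we have $d(y,a)=\min_{z\in B(c,R)}\big(d(y,z)+d(z,a)\big)$. The assertion follows.
\end{proof}

We call the restriction of $d(x,\cdot)$ to $B(c,R)$ the \emph{profile} of $x$ at $c$, and its class modulo constants the \emph{type} of $x$ at $c$. In each proof, $R$ is a fixed radius large enough for the uses of Lemma~\ref{geom}\,d) made there. There are boundedly many types at $c$. Hence there are boundedly many profiles on any set on which $d(c,\cdot)$ varies by a bounded amount.

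\begin{defi}
A \emph{$\lambda$-rectangle} with centre $c$ is a set $U\times V\subset X\times X$ such that $c\in I_\lambda(x,a)$ for all $(x,a)\in U\times V$, and $d(c,\cdot)$ varies by at most $\lambda$ on $U$ and on $V$.
\end{defi}

\subsection{The Rips complex and its pieces}

Put $L=\delta+1$ and $N=2L$. Let $\Delta$ be the set of subsets of $X$ of diameter at most $N$, \emph{including the empty set}. Order each $\sigma=\{a_1,\dots,a_q\}\in\Delta$ once and for all, and put $e_\sigma=e_{a_1}\wedge\dots\wedge e_{a_q}$. We call $q$ the degree; it is bounded. The $e_\sigma$ span a $\Gamma$-invariant subspace $\C[\Delta]$ of the exterior algebra of $\C[X]$. It carries the augmented simplicial boundary $\partial$, with $\partial e_a=e_\emptyset$. We write $\pi$ for the unitary representation of $\Gamma$ on its completion $\ell^2(\Delta)$.

The \emph{level} of $(x,\sigma)\in X\times\Delta$ is $n(x,\sigma)=\max_{a\in\sigma}d(x,a)$, with $n(x,\emptyset)=0$. We partition $X\times\Delta$ into \emph{pieces}: the set $X\times\{\emptyset\}$, and the sets
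$$Z_{n,j}=\{(x,\sigma):\ \sigma\ne\emptyset,\ \ n(x,\sigma)=n,\ \ n(o,\sigma)-|x|=j\},\qquad |j|\le n .$$
The level is $\Gamma$-invariant, but the pieces need not be.

\begin{lem}\label{blocks}
Let $\lambda_0=N+\delta+1$ and $k=\lfloor(n-j)/2\rfloor$. The piece $Z_{n,j}$ is a union of sets $U\times V$, called blocks, with the following properties.

a) The sets $U$ are pairwise disjoint, and each $\sigma$ lies in $V$ for boundedly many blocks.

b) Each block has a centre $c$ such that, for $x\in U$ and $a\in\sigma\in V$,
$$d(x,c)=k,\qquad c\in I_0(x,o)\cap I_{\lambda_0}(x,a)\cap I_{\lambda_0}(o,a).$$
Moreover $U\times\bigcup_{\sigma\in V}\sigma$ is a $\lambda_0$-rectangle with centre $c$.
\end{lem}

\begin{proof}
If $(x,\sigma)\in Z_{n,j}$, the triangle inequality gives $0\le k\le|x|$. For each such $x$ choose $c=c(x)\in I_0(x,o)$ at distance $k$ from $x$. For $a\in\sigma$, \eqref{H} gives
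$$n-N-k\le d(a,c)\le\max(n-k,\ j+k)+\delta=n-k+\delta .$$
Hence $d(x,c)+d(c,a)\le n+\delta$ and $|c|+d(c,a)\le n(o,\sigma)+\delta+1$. It follows that $c\in I_{\lambda_0}(x,a)\cap I_{\lambda_0}(o,a)$.

Partition these points $x$ into sets $U$ according to $c(x)$ and the profile of $x$ at $c(x)$. We have $|x|=|c|+k$, so by Lemma~\ref{geom}\,d) the set $V=\{\sigma:(x,\sigma)\in Z_{n,j}\}$ is the same for all $x\in U$. This gives blocks satisfying b). Given $\sigma$ and $a\in\sigma$, the centre of a block with $\sigma\in V$ lies in $I_{\lambda_0}(o,a)$ and satisfies $|c|=n(o,\sigma)-j-k$. By Lemma~\ref{geom}\,a) there are boundedly many such centres, and each carries boundedly many profiles.
\end{proof}

\subsection{Construction of the contraction}

We use Rips's contraction, averaged over all choices. For $i\ge-1$, let $\mu^i_x(a)\in\C[X]$ be equal to $e_a$ if $d(x,a)\le i$. Otherwise let it be the uniform probability measure on the points of $I_0(x,a)$ at distance $\max(i-L,0)$ from $x$. For $i\ge0$ and $q\geq 1$, define $h^i_x(e_{a_1}\wedge\dots\wedge e_{a_q})$ as the antisymmetrization in $a_1,\dots,a_q$ (the signed average over all orderings) of the prism
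$$\sum_{t=1}^q(-1)^{t-1}\,\mu_x^{i-1}(a_1)\wedge\dots\wedge\mu_x^{i-1}(a_t)\wedge\mu^i_x(a_t)\wedge\dots\wedge\mu^i_x(a_q).$$
This chain has $\ell^1$ norm at most $q$. It vanishes if $i>n(x,\sigma)$, since every term then contains a factor $e_a\wedge e_a$. For $0\le i\le n(x,\sigma)$ and $a\in\sigma$, every point $b$ in the support of $\mu_x^i(a)$ or of $\mu_x^{i-1}(a)$ satisfies
\begin{equation}\label{support}
b\in I_0(x,a),\qquad i-N\le d(x,b)\le i .
\end{equation}
Put $h_xe_\sigma=\sum_{i\ge0}h^i_xe_\sigma$ for $\sigma\neq\emptyset$, and $h_xe_\emptyset=e_x$. Clearly $\pi(g)h_x\pi(g)^{-1}=h_{gx}$.

\begin{lem}\label{contraction}
The chains $h^i_xe_\sigma$ belong to $\C[\Delta]$, and $\partial h_x+h_x\partial=1$.
\end{lem}

\begin{proof}
We check that the supports of the $\mu_x^i(a)$ and $\mu_x^{i-1}(a)$, for $a\in\sigma$, have a union of diameter at most $N$. If $i\le L$, this union lies in $B(x,L)$. If $i>L$, each of its points is either a vertex of $\sigma$ in $B(x,i)$, or a point $b\in I_0(x,a)$ with $a\in\sigma$, $d(a,b)\ge L$ and $d(x,b)\in\{i-L-1,i-L\}$. For such a $b$ and any $a'\in\sigma$, \eqref{H} gives
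$$d(a',b)\le\max\big(d(a',x)-d(x,b),\ L\big)+\delta .$$
If $d(x,a')\le i$, this is at most $L+1+\delta=N$. If $b'\in I_0(x,a')$ is another point of the second kind, it is at most $d(a',b')+1+\delta$. A second use of~\eqref{H} then gives $d(b,b')\le2\delta+1\le N$.

By the prism identity, $\partial h_x^i+h_x^i\partial=\Lambda\mu_x^i-\Lambda\mu_x^{i-1}$, where $\Lambda$ denotes the induced map on the exterior algebra and $h^i_xe_\emptyset=0$. The sum over $i$ is $1-\Lambda\mu_x^{-1}$. The map $\Lambda\mu_x^{-1}$ fixes $e_\emptyset$, sends every $e_a$ to $e_x$ and vanishes in higher degrees. It is exactly the contribution of $h_xe_\emptyset=e_x$.
\end{proof}

\subsection{Construction of an averaged distance}

By a \emph{cross difference} of a kernel $\psi$ we mean an expression $\psi(x,a)-\psi(x',a)-\psi(x,a')+\psi(x',a')$.

Let $S,S'\subset X$ be finite and nonempty. Call $x,x'\in S$ equivalent if $d(x,\cdot)-d(x',\cdot)$ is constant on $S'$, and define equivalence on $S'$ symmetrically. Let $m(S,S')$ be the number of classes in $S$ plus the number of classes in $S'$. Choose sets of representatives $S_0\subset S$ and $S'_0\subset S'$. For $(x,a)\in S\times S'$, put
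$$d_{S,S'}(x,a)=\frac1{\#S_0\,\#S_0'}\sum_{x'\in S_0,\ a'\in S'_0}\big(d(x,a')+d(x',a)-d(x',a')\big).$$
This does not depend on the representatives. Its cross differences vanish, because it is a function of $x$ plus a function of $a$.

When $S$ and $S'$ are enlarged, inequivalent points remain inequivalent. So $m(S,S')$ can only increase. If it does not change, then $S_0$ and $S_0'$ are still sets of representatives, and $d_{S,S'}(x,a)$ does not change either.

For an integer $k$ with $0\le 2k\le d(x,a)$, put
$$d_k(x,a)=d_{B(x,k),B(a,k)}(x,a).$$
This kernel is symmetric and $\Gamma$-invariant.

\begin{lem}\label{dk}
a) We have $|d_k-d|\le12\delta$.

b) Let $d(x,x')\le l$ and $d(a,a')\le l$. The cross difference of $d_k$ at these four points vanishes for all but at most $C(l)$ of the integers $k\geq 0$ with $2(k+l)\le d(x,a)$.

c) On a $\lambda$-rectangle on which $d\ge2k$, the rank of the matrix $d_k$ is bounded independently of $k$ and of the rectangle.
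\end{lem}

\begin{proof}
a) Take $c\in I_0(x,a)$ at distance at least $k$ from $x$ and from $a$. Two uses of Lemma~\ref{geom}\,c) give $c\in I_{6\delta}(x',a')$ for all $x'\in B(x,k)$ and $a'\in B(a,k)$. The cross differences of $d$ on $B(x,k)\times B(a,k)$ are therefore at most $12\delta$, and $d(x,a)-d_k(x,a)$ is an average of them. We also see, by Lemma~\ref{geom}\,d), that points of one ball with the same type at $c$ are equivalent. Hence $m_k=m(B(x,k),B(a,k))$ is bounded.

b) The sequence $m_k$ is nondecreasing and bounded. So, with at most $C(l)$ exceptions, we have $k\ge l$ and $m_{k-l}=m_{k+l}$. Let $(y,b)$ be any of the four pairs. Then $B(x,k-l)\subset B(y,k)\subset B(x,k+l)$, and likewise for $a$ and $b$. Consequently $d_k(y,b)=d_{B(x,k+l),B(a,k+l)}(y,b)$, and the cross difference vanishes.

c) Let $U\times V$ be the rectangle and $c$ its centre. After splitting it into at most $(\lambda+1)^2$ rectangles, we may assume that $d(c,\cdot)$ is constant on $U$ and on $V$. One of these two constants is at least $k$; by symmetry, suppose it is the one on $V$. Attach to $x\in U$ its profile at $c$ and the set of types at $c$ of the points of $B(x,k)$. These data take boundedly many values. It suffices to show that two points $x,\tilde x\in U$ with the same data give the same row.

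Fix $a\in V$ and put $S'=B(a,k)$. By its definition, $d_k(x,a)$ is determined by the function $d(x,\cdot)$ on $S'$ and by the set
$$\Omega(x)=\{d(y,\cdot)|_{S'}\text{ modulo constants}:\ y\in B(x,k)\}.$$
Parts c) and d) of Lemma~\ref{geom} give $d(x,\cdot)=d(\tilde x,\cdot)$ on $S'$. Now let $y\in B(x,k)$. By~\eqref{H}, $c$ lies in $I_{\lambda+\delta}(x,y)$ or in $I_{\lambda+\delta}(y,a)$. In the first case $d(\tilde x,y)=d(x,y)$ by Lemma~\ref{geom}\,d), so $y\in B(\tilde x,k)$. In the second case choose $\tilde y\in B(\tilde x,k)$ with the same type as $y$. Then $d(y,\cdot)-d(\tilde y,\cdot)$ is constant on $S'$, by the same two parts of the lemma. Thus $\Omega(x)\subset\Omega(\tilde x)$, and equality holds by symmetry.
\end{proof}

For $\sigma\ne\emptyset$, let $d_k(x,\sigma)$ be the average of $d_k(x,a)$ over $a\in\sigma$. Put $\kappa(n)=\lfloor n/(2N)\rfloor$, and note that $2\kappa(n)\le\min(n/4,\max(n-N,0))$. Our weight is the $\Gamma$-invariant function
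$$\rho(x,\sigma)=\frac1{\kappa(n)+1}\sum_{k=0}^{\kappa(n)}d_k(x,\sigma),\quad\text{where }n=n(x,\sigma);\qquad\rho(x,\emptyset)=0 .$$

\section{Construction of the norm}

\subsection{Schur multipliers}

For a function $\psi$ on $X\times\Delta$, let $\|\psi\|_{\Sch}$ be the infimum of $\sup_x\|u_x\|\sup_\sigma\|v_\sigma\|$ over all factorizations $\psi(x,\sigma)=\langle u_x,v_\sigma\rangle$ in a Hilbert space. This norm is submultiplicative and dominates the supremum norm. It does not increase when $\psi$ is composed with maps $X\to X$ and $\Delta\to\Delta$.

\begin{lem}\label{rank}
Let $\psi$ be a real function on $Z=Z_{n,j}$ which has rank at most $r$ on each block. Then $\|\psi1_Z\|_{\Sch}\le C\sqrt r\,\sup_Z|\psi|$. In particular $\|1_Z\|_{\Sch}\le C$ for every piece $Z$.
\end{lem}

\begin{proof}
On a block $U\times V$, the rows span a subspace of $\ell^\infty(V)$ of dimension at most $r$. By John's theorem it has a Euclidean norm lying between $\|\cdot\|_\infty$ and $\sqrt r\,\|\cdot\|_\infty$. Let $u_x$ be the row of $x$, and let $v_\sigma$ represent evaluation at $\sigma$. Then $\|u_x\|\le\sqrt r\sup_Z|\psi|$ and $\|v_\sigma\|\le1$. Take the direct sum of these factorizations over all blocks, and use Lemma~\ref{blocks}\,a).
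\end{proof}

Let $\theta:X\to X$ move points by at most $l$. Let $\beta:\Delta\to\Delta$ fix $\emptyset$ and send each nonempty simplex to a nonempty subset of itself. We write
$$\square\psi(x,\sigma)=\psi(x,\sigma)-\psi(\theta x,\sigma)-\psi(x,\beta\sigma)+\psi(\theta x,\beta\sigma).$$

\begin{lem}\label{rho}
Let $Z$ be a piece of level $n$.

a) We have $\|(\rho-n)1_Z\|_{\Sch}\le C$.

b) For $n\ge C(l)$, we have $\|(\square\rho)1_Z\|_{\Sch}\le C(l)\,n^{-1/2}$.
\end{lem}

\begin{proof}
We may assume that $Z=Z_{n,j}$. Lemmas~\ref{blocks}\,b), \ref{dk} and~\ref{rank} give
\begin{equation}\label{dkschur}
\|(d_k-n)1_Z\|_{\Sch}\le C\qquad\text{for }0\le 2k\le\max(n-N,0).
\end{equation}
Averaging over $k$ proves a).

For b), let $\rho'$ be the average of $d_k$ over the fixed range $0\le k\le\kappa(n)$. As $(x,\sigma)$ runs through $Z$, the four pairs occurring in $\square$ stay in $C(l)$ pieces $Z'$, whose levels $n'$ satisfy $|n'-n|\le l+N$. On such a piece, $\rho-\rho'$ is a combination of the $d_k-n'$ whose coefficients have absolute sum at most $C(l)/n$. So~\eqref{dkschur} gives $\|\square(\rho-\rho')1_Z\|_{\Sch}\le C(l)/n$.

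It remains to treat $\square\rho'$. By Lemma~\ref{dk}\,a) and b), its supremum on $Z$ is at most $C(l)/n$. Applying $\theta$ to the first side of a $\lambda_0$-rectangle gives a $(\lambda_0+2l)$-rectangle. So by Lemma~\ref{dk}\,c), each $\square d_k$ has rank at most $C(l)$ on each block, and $\square\rho'$ has rank at most $C(l)\,n$. Lemma~\ref{rank} now gives the bound $C(l)\,n^{-1/2}$.
\end{proof}

\subsection{Formula for the norm}

Let $\cH=\bigoplus_{x\in X}\cH_x$ be any Hilbert sum. An operator $T$ on $\cH$ has \emph{propagation} at most $l$ if it maps each $\cH_x$ into the sum of the $\cH_{x'}$ with $d(x,x')\le l$. We regard vectors of $\ell^2(\Delta)\otimes\cH$ as functions $f$ on $X\times\Delta$ with $f(x,\sigma)\in\cH_x$. We write $\|f\|_2$ for the Hilbert norm, and $T$ for $1\otimes T$. Let $Q_R$ be the projection onto levels at most $R$, and let $\cD$ be the union of the ranges of the $Q_R$.

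If $f(x,\cdot)$ has finite support for each $x$, put
\begin{equation}\label{star}
\|f\|_\star=\sup_w\Big(\sum_{x\in X}\Big\|\sum_{\sigma\in\Delta}w_\sigma\otimes f(x,\sigma)\Big\|^2\Big)^{1/2},
\end{equation}
where $(w_\sigma)$ runs over all families in the unit ball of a Hilbert space. Let $E$ be the completion of $\cD$ for the norm
$$\|f\|_E=\sum_{\text{pieces }Z}\|1_Zf\|_\star .$$
Since this is an $\ell^1$ sum, the norm of an operator on $E$ can be computed on functions supported in a single piece.

\begin{lem}\label{norm}
Let $f\in\cD$.

a) For every function $\psi$ on $X\times\Delta$, we have $\|\psi f\|_\star\le\|\psi\|_{\Sch}\|f\|_\star$.

b) If $f$ is supported in $m$ pieces, then $\|f\|_2\le\|f\|_\star\le\|f\|_E\le Cm\|f\|_\star$. The three norms are equivalent on the range of each $Q_R$.

c) If $T$ is a bounded operator on $\cH$ of propagation at most $l$, then $\|T\|_E\le C(l+1)^2\|T\|$, with $C$ independent of $l$.

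d) Let $\beta:X\times\Delta\to\Delta$ depend on only one of its two variables, and put $(\beta_*f)(x,\sigma')=\sum_{\sigma:\,\beta(x,\sigma)=\sigma'}f(x,\sigma)$. Then $\|\beta_*f\|_\star\le\|f\|_\star$.
\end{lem}

\begin{proof}
a) If $\psi(x,\sigma)=\langle u_x,v_\sigma\rangle$, the inner sum for $\psi f$ is obtained from $\sum_\sigma(v_\sigma\otimes w_\sigma)\otimes f(x,\sigma)$ by pairing the first factor with $u_x$.

b) For the first inequality take the $w_\sigma$ orthonormal. The second is the triangle inequality, and the third follows from a) and Lemma~\ref{rank}. On the range of $Q_R$, the number of terms of each inner sum is bounded in terms of $R$. So Cauchy--Schwarz bounds $\|f\|_\star$ by a multiple of $\|f\|_2$.

c) The quantity under the supremum in~\eqref{star} is the norm of $\sum_\sigma w_\sigma\otimes f(\cdot,\sigma)$. Hence $\|Tf\|_\star\le\|T\|\,\|f\|_\star$. If $f$ is supported in one piece, then $Tf$ is supported in at most $(2l+1)^2$ pieces, and b) applies.

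d) If $\beta$ depends only on $\sigma$, use the family $(w_{\beta(\sigma)})$. If it depends only on $x$, the inner sum for $\beta_*f$ is $w_{\beta(x)}\otimes\sum_\sigma f(x,\sigma)$. Compare it with the inner sum for $f$ and a constant family of unit vectors.
\end{proof}

\subsection{Continuity of $\partial$ and $h$}

Let $\partial$ and $h$ act on $\cD$ by applying $\partial$ and $h_x$ to $f(x,\cdot)$. Neither raises the level. For an operator $\Phi$ on $\cD$, let $\Phi_r$ be the part of $\Phi$ which lowers the level by exactly $r$. Note that $\|\Phi_r\|\le\|\Phi\|$ both in $E$ and in the Hilbert norm.

We shall also use the decomposition
\begin{equation}\label{faces}
\partial=\varepsilon+\sum_t\partial^t .
\end{equation}
Here $\varepsilon$ is the part of $\partial$ from degree $1$ to degree $0$. The operator $\partial^t$ removes the $t$-th vertex, with the appropriate sign, from simplices of degree at least $\max(t,2)$, and is zero on the others.

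\begin{prop}\label{continuity}
For $\Phi=\partial$ or $h$ and every $r\ge0$, we have $\|\Phi_r\|_E\le C$ and $\|\Phi_r\|_2\le CK^r$.
\end{prop}

\begin{proof}
For fixed $x$, the matrix of $\Phi_r$ has bounded entries and boundedly many nonzero entries in each column. It has at most $CK^r$ in each row, because the vertices of $\sigma$ lie within $r+O(1)$ of those of $\Phi_re_\sigma$ (or of $x$, in the case of $\varepsilon$). This gives the Hilbert estimate.

Each term of~\eqref{faces} is multiplication by a function of $\sigma$ with values in $\{0,\pm1\}$, followed by some $\beta_*$ with $\beta$ depending only on $\sigma$. It sends each piece into boundedly many pieces. So it is bounded on $E$ by Lemma~\ref{norm}. On the piece $X\times\{\emptyset\}$, we have $h=\beta_*$ with $\beta(x)=\{x\}$.

It remains to bound $h_rf$ for $f$ supported in $Z=Z_{n,j}$. By~\eqref{support}, only the $h^i$ with $n-r\le i\le n-r+N$ contribute. So it suffices to prove
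\begin{equation}\label{hi}
\|h^if\|_E\le C\|f\|_\star\qquad(0\le i\le n).
\end{equation}
Let $k$ be as in Lemma~\ref{blocks}, let $U\times V$ be a block with centre $c$, and put $\lambda=4\lambda_0+\delta$. Let $x\in U$ and $a\in\sigma\in V$, and let $b$ be in the support of $\mu^i_x(a)$ or $\mu_x^{i-1}(a)$.

\smallskip
\noindent\emph{First case: $i\le k$.} By~\eqref{support} and Lemma~\ref{geom}\,b),
$$b\in I_\lambda(x,c)\quad\text{and}\quad c\in I_\lambda(b,a).$$
The first relation gives $b\in I_\lambda(x,o)$, and $d(x,b)=i+O(1)$. So $|b|-|x|=-i+O(1)$. By Lemma~\ref{geom}\,a), $b$ lies in a set of bounded cardinality \emph{which depends only on $x$} (for our fixed $n,j,i$).

Let $\tilde a$ be a vertex of a simplex of $V$, with the same profile at $c$ as $a$. The second relation and Lemma~\ref{geom}\,d) give $d(\tilde a,b)=d(a,b)$, and likewise $d(\tilde a,x)=d(a,x)$. So $b\in I_0(x,\tilde a)$. By symmetry $\mu^i_x(\tilde a)=\mu^i_x(a)$ and $\mu^{i-1}_x(\tilde a)=\mu^{i-1}_x(a)$. Hence the array $(h_x^ie_\sigma)_{x\in U,\sigma\in V}$ has boundedly many distinct columns.

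\smallskip
\noindent\emph{Second case: $i>k$.} This time~\eqref{support} and Lemma~\ref{geom}\,b) give
$$b\in I_\lambda(c,a)\quad\text{and}\quad c\in I_\lambda(x,b).$$
The first relation gives $b\in I_{\lambda+\lambda_0}(o,a)$, and $d(a,b)=n-i+O(1)$. So $|b|-|x|=j-n+i+O(1)$, and $b$ lies in a set of bounded cardinality \emph{which depends only on $\sigma$}.

Let $\tilde x\in U$ have the same profile at $c$ as $x$. Then $d(\tilde x,b)=d(x,b)$ by the second relation, and $d(\tilde x,a)=d(x,a)$. So the measures $\mu^i(a)$ and $\mu^{i-1}(a)$ are the same for $\tilde x$ as for $x$. Hence the array has boundedly many distinct rows.

\smallskip
In both cases $h^if$ is supported in boundedly many pieces. Enumerate the simplices contained in the set of bounded cardinality as $\beta_1,\dots,\beta_M$, with $M=O(1)$. These are functions of $x$ alone in the first case, and of $\sigma$ alone in the second. Let $\psi_t(x,\sigma)$ be the coefficient of $e_{\beta_t}$ in $h^i_xe_\sigma$; where the list has fewer than $t$ terms, take $\psi_t=0$ and $\beta_t$ arbitrary. Then
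$$h^if=\sum_{t=1}^M(\beta_t)_*(\psi_t1_Zf).$$
Each $\psi_t$ is bounded and has bounded rank on each block. Lemmas~\ref{rank} and~\ref{norm} give~\eqref{hi}.
\end{proof}

\subsection{Conjugated operators and commutators}

For an operator $\Phi$ on $\cD$, put $\Phi(\tau)=e^{\tau\rho}\Phi e^{-\tau\rho}$. By Lemmas~\ref{rho}\,a) and~\ref{norm}\,a), multiplication by $\zeta(x,\sigma)=\rho(x,\sigma)-n(x,\sigma)$ is bounded on $E$. It is also bounded for the Hilbert norm. We have
\begin{equation}\label{conj}
\Phi(\tau)=\sum_re^{-\tau r}\,e^{\tau\zeta}\,\Phi_r\,e^{-\tau\zeta}.
\end{equation}
By Proposition~\ref{continuity}, for $\Phi=\partial$ or $h$ this series converges in operator norm on $E$ \emph{for every $\tau>0$}, and its sum is norm continuous in $\tau$. We fix $\tau_1>\log K$. For $\tau=\tau_1$ the series also converges for the Hilbert norm.

If $T$ is an operator on $\cH$ of propagation at most $l$, then $T_r=0$ for $|r|>l$. So $T(t)$ is norm continuous in $t$, and Lemma~\ref{norm}\,c) gives, with $C$ independent of $l$,
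\begin{equation}\label{growth}
\|T(t)\|_E\le C(l+1)^3e^{tl}\|T\|\qquad(0\le t\le1).
\end{equation}

\begin{prop}\label{commutator}
Let $T$ be a bounded operator on $\cH$ of finite propagation, and let $t\ge0$ and $\tau>0$. Then $\|[T(t),\partial(\tau)](1-Q_R)\|_E\to0$ as $R\to\infty$. For $\tau=\tau_1$ the same holds for the Hilbert norm.
\end{prop}

\begin{proof}
We treat the terms of~\eqref{faces} separately. On level $n$ we have $\varepsilon=\varepsilon_n$. So $\|\varepsilon(\tau)(1-Q_R)\|\to0$ by~\eqref{conj} and Proposition~\ref{continuity}. As $T(t)$ is bounded and changes the level by a bounded amount, this settles $\varepsilon$.

Let $\Phi$ be one of the other terms, and $\beta$ the corresponding face map, with $\beta\sigma=\sigma$ when $\Phi e_\sigma=0$. Put $s=\tau-t$. Then $[T(t),\Phi(\tau)]$ is the conjugate of $[T,\Phi(s)]$ by $e^{t\rho}$. This last commutator changes the level by a bounded amount, so by~\eqref{conj} it suffices to treat $[T,\Phi(s)]$.

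Since $X$ has bounded degree, $T$ is a finite sum of bounded operators which map each $\cH_x$ into $\cH_{\theta x}$, for maps $\theta:X\to X$ of bounded displacement. Assume that $T$ is of this form. It commutes with $\Phi$, and comparing the weights gives $\Phi(s)T=T\Phi(s)e^{s\square\rho}$. Hence
$$[T,\Phi(s)]=T\,\Phi(s)\,(1-e^{s\square\rho}).$$
The operator $T\Phi(s)$ is bounded for both norms. By Lemma~\ref{rho}\,b), the last factor has norm $O(R^{-1/2})$ on levels greater than $R$, again for both norms.
\end{proof}

\section{End of the homotopy}

\subsection{The class $\omega$}

For $x\in X$, let $\fd_x$ and $\fh_x$ be the conjugates of $\partial$ and $h_x$ by $e^{\tau_1\rho(x,\cdot)}$. They are bounded on $\ell^2(\Delta)$, by the previous section with $\cH=\ell^2(X)$. Apart from the augmentation, which has rank one, the matrix of $\fd_x-\fd_{x'}$ has boundedly many nonzero entries in each row and column. These entries tend to $0$ at infinity by Lemma~\ref{rho}\,b). So $\fd_x-\fd_{x'}$ is compact.

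Write $\fd=\fd_o$, $\fh=\fh_o$ and $D=\fd+\fd^*$. Since $\fd^2=0$ and $\fd\fh+\fh\fd=1$, we have
$$\|D\xi\|^2=\|\fd\xi\|^2+\|\fd^*\xi\|^2,\qquad\|\xi\|\le\|\fh\|\,(\|\fd\xi\|+\|\fd^*\xi\|).$$
Thus $D$ is invertible. Put $F=D|D|^{-1}$, and grade $\ell^2(\Delta)$ by the parity of the degree. As $\pi(g)\fd\pi(g)^{-1}=\fd_{go}$, the operator $\pi(g)F\pi(g)^{-1}-F$ is compact and locally constant in $g$. So $(\ell^2(\Delta),\pi,F)$ defines a class $\eta\in KK_\Gamma(\C,\C)$. We put
$$\omega=1-\eta .$$

\begin{proof}[Proof of Theorem~\ref{omega}\,a)]
Let $Y=(\Delta\setminus\{\emptyset\})\cup\partial X$ be the compactification in which simplices converge to a boundary point when their vertices do. The action of $\Gamma$ is proper on the first part and amenable on the second. It is therefore Borel amenable on $Y$, hence amenable by (A).

The line $\C e_\emptyset$ is even and carries the trivial representation. So $-\omega=\eta-1$ is represented by the compression of $F$ to $\ell^2(\Delta\setminus\{\emptyset\})$. Let $\varphi\in C(Y)$ act by multiplication, and by $0$ on $e_\emptyset$. Its values at a simplex and at a nonempty face of it differ by an amount which tends to $0$ at infinity. So $\varphi$ commutes modulo compact operators with $\fd$ and $\fd^*$, and hence with $F$. The compression of $F$ is therefore a cycle for $KK_\Gamma(C(Y),\C)$.
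\end{proof}

It remains to prove that $\eta$ acts as $0$ on $K_*(B)$, where $B=C^*_{\red}(G,A)$. Replacing $A$ by $C_0(\R)\otimes A$, we need only treat $K_0$.

\subsection{The index of a complex}\label{index}

Let $\mathcal B$ be a unital Banach algebra with a closed ideal $J$. Suppose that $1$ is a finite sum of orthogonal idempotents indexed by degrees. Let $u,v\in\mathcal B$ have degrees $-1$ and $+1$, with $u^2=0$ and $uv+vu=1$. Let $p$ be an idempotent of degree $0$ with $[p,u]\in J$. Then
$$\big(p(u+v)p\big)^2\equiv p+(pvp)^2\pmod J,$$
and $pvp$ is nilpotent because it raises the degree. So $p(u+v)p$, viewed as a map from the even part of $p$ to its odd part, is invertible modulo $J$. It defines a class
$$\Ind(p,u)\in K_0(\mathcal B,J)=K_0(J).$$
No hypothesis on $[p,v]$ is needed. This class is natural, and invariant under norm continuous deformations of $(p,u,v)$. It does not depend on $v$, since the admissible $v$ form a convex set. It is zero if $[p,u]=0$, because the congruence is then an equality.

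\subsection{The regular representation}

Represent $A$ faithfully and nondegenerately on a Hilbert space $H_A$. Let $\cH=L^2(G,H_A)$, for a right Haar measure. The regular representation
$$(a\xi)(y)=y(a)\xi(y),\qquad(u_g\xi)(y)=\xi(yg)\qquad(a\in A,\ g,y\in G)$$
embeds $B$ in the operators on $\cH$. Put $B^+=B+\C1$. Let $\cH_x$ consist of the functions supported in $\{y:yo=x\}$. Elements of $C_c(G,A)$ then have finite propagation.

The descent of $\eta$ is the cycle $(\ell^2(\Delta)\otimes B,\Pi,F\otimes1)$, where
$$\Pi(f)=\int_G\pi(g)\otimes f(g)u_g\,dg\qquad(f\in C_c(G,A)).$$
As $F^2=1$, this cycle extends unitally to $B^+$. It sends the class of a projection $p$ over $B^+$ to the index of $\Pi(p)(F\otimes1)\Pi(p)$ in $K_0(\cK\otimes B)=K_0(B)$, where $\cK=\cK(\ell^2(\Delta))$. We must show that this index is $0$. We suppress the matrix size $m$ of $p$ from the notation; this amounts to writing $\cH$, $B$, $B^+$ for $\cH^m$, $M_m(B)$, $M_m(B^+)$.

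Let $W$ be Fell's unitary on $\ell^2(\Delta)\otimes\cH$, given by $(W\xi)(y)=(\pi(y)\otimes1)\xi(y)$. Then
\begin{equation}\label{fell}
W\Pi(b)W^*=1\otimes b\quad(b\in B^+),\qquad W(\Phi_o\otimes1)W^*=\bigoplus_x\Phi_x\otimes1_{\cH_x}
\end{equation}
for every $\Gamma$-equivariant family $(\Phi_x)_{x\in X}$ of operators on $\ell^2(\Delta)$. In particular $W^*Q_RW$ is the projection onto the finitely many simplices contained in $B(o,R)$.

Let $\cR$ be the set of operators $\Phi$ on $\cD$ such that
\begin{itemize}
\item $\Phi$ is bounded for $\|\cdot\|_E$ and $\|\cdot\|_2$, and changes the level by a bounded amount;
\item the matrix of $W^*\Phi W$, indexed by $\Delta\times\Delta$, has entries in $B^+$.
\end{itemize}
These matrices have finitely many nonzero entries in each row and column. So $\cR$ is an algebra. The finite matrices with entries in $B$ belong to $\cR$ by Lemma~\ref{norm}\,b), and form an ideal $\cJ$. Let $\cJ_E\subset\cR_E$ be the completions for the operator norm on $E$. Let $\cJ'\subset\cR'$ be the completions for the maximum of the two operator norms. The identity and $\Phi\mapsto W^*\Phi W$ give homomorphisms of pairs
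\begin{equation}\label{pairs}
(\cR_E,\cJ_E)\longleftarrow(\cR',\cJ')\longrightarrow\big(M(\cK\otimes B),\ \cK\otimes B\big).
\end{equation}

\begin{lem}\label{sameK}
Both maps in~\eqref{pairs} induce isomorphisms on $K_0$ of the ideals.
\end{lem}

\begin{proof}
Each ideal is the closure of the increasing union of the algebras $Q_R\cJ Q_R$. These are matrix algebras over $B$, and on each of them the three operator norms are equivalent, by Lemma~\ref{norm}\,b). The lemma follows from the continuity of $K_0$ for Banach algebras.
\end{proof}

By~\eqref{fell}, $\cR$ contains the projections onto the various degrees, the operators $\partial_r$, $h_r$ and $e^{\tau\zeta}$, and $\alpha(t)$ for $\alpha\in C_c(G,A)+\C1$. Hence $\partial(\tau)$ and $h(\tau)$ belong to $\cR_E$ for all $\tau>0$, and to $\cR'$ for $\tau=\tau_1$. They satisfy the conditions on $u$ and $v$ in \S\ref{index}, since these identities hold on $\cD$. The scalar part of $\alpha$ commutes with $\partial(\tau)$, so $[\alpha(t),\partial(\tau)]Q_R\in\cJ$. Proposition~\ref{commutator} now gives
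\begin{equation}\label{inJ}
[\alpha(t),\partial(\tau)]\in\cJ_E\quad(t\ge0,\ \tau>0),\qquad[\alpha,\partial(\tau_1)]\in\cJ' .
\end{equation}

\subsection{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{omega}\,b)]
Let $\chi$ be the indicator function of $\{\operatorname{Re}z>1/2\}$. It is holomorphic on $\{|z-z^2|<1/4\}$. Up to equivalence, we may assume that $p=\chi(\alpha)$, where $\alpha\in C_c(G,A)+\C1$ is self-adjoint and $\|\alpha-\alpha^2\|\le1/8$. Let $l$ be the propagation of $\alpha$, and choose $\tau_0\in(0,1]$ with $e^{2l\tau_0}<2$.

Applying~\eqref{growth} to $(\alpha-\alpha^2)^k$ gives, for $0\le t\le\tau_0$,
$$\big\|\big(\alpha(t)-\alpha(t)^2\big)^k\big\|_E\le C(2kl+1)^3\big(e^{2l\tau_0}/8\big)^k .$$
So $\alpha(t)-\alpha(t)^2$ has spectral radius less than $1/4$, and $p_t=\chi(\alpha(t))$ is a continuous path of idempotents in $\cR_E$. By~\eqref{inJ}, each $p_t$ commutes modulo $\cJ_E$ with every $\partial(\tau)$.

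The operators $\alpha$ and $\partial$ act on different variables, so they commute exactly. Hence $p_{\tau_0}$ commutes exactly with $\partial(\tau_0)$. Moving first $t$ from $\tau_0$ to $0$, then $\tau$ from $\tau_0$ to $\tau_1$, we get in $K_0(\cJ_E)$
$$0=\Ind\big(p_{\tau_0},\partial(\tau_0)\big)=\Ind\big(p_0,\partial(\tau_0)\big)=\Ind\big(p_0,\partial(\tau_1)\big).$$

For $t=0$ the spectral radius estimate also holds in $\cR'$. So $\chi(\alpha)$ is defined in $\cR'$, and its images under~\eqref{pairs} are $p_0$ and $\Pi(p)$. By~\eqref{inJ} the last index comes from $K_0(\cJ')$. Lemma~\ref{sameK} then shows that
$$\Ind\big(\Pi(p),\fd\otimes1\big)=0\quad\text{in }K_0(\cK\otimes B).$$

Finally, $|D|$ has degree $0$ and commutes with $\fd$. So the operators $u=\fd|D|^{-s}$ and $v=\fd^*|D|^{s-2}$, for $0\le s\le1$, satisfy the conditions of \S\ref{index}. Tensored with $1$, they commute with $\Pi(p)$ modulo $\cK\otimes B$, because $\fd\otimes1$ and its adjoint do. At $s=0$ we have $u=\fd$, and at $s=1$ we have $u+v=F$. Thus $\Pi(p)(F\otimes1)\Pi(p)$ has index $0$. So $\eta$ acts as $0$, and $\omega$ acts as the identity.
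\end{proof}

This completes the proof of Theorem~\ref{main}.

\section*{Index of notation}

\noindent\S1: $X$, $\delta$, $K$, $\Gamma$, $o$, $|x|$.

\noindent\S3.1: $I_\lambda(x,a)$, profile, type, $\lambda$-rectangle.

\noindent\S3.2: $L$, $N$, $\Delta$, $\partial$, $\pi$, level $n(x,\sigma)$, pieces $Z_{n,j}$, blocks, $\lambda_0$.

\noindent\S3.3--3.4: $\mu_x^i$, $h_x^i$, $h_x$, $d_k$, $\kappa(n)$, $\rho$.

\noindent\S4: $\|\cdot\|_{\Sch}$, $\square$, $Q_R$, $\cD$, $\|\cdot\|_\star$, $E$, $\Phi_r$, $\Phi(\tau)$, $\tau_1$.

\noindent\S5: $\fd$, $F$, $\eta$, $\omega$, $\Ind$, $\Pi$, $W$, $\cR$, $\cJ$.

\end{document}
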